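\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\newcommand{\W}{\mathsf W_1}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\GG}{\mathbb G}
\newcommand{\K}{\mathsf K}
\newcommand{\cK}{\mathcal K}
\newcommand{\cE}{\mathcal E}
\newcommand{\cc}{\mathfrak c}
\newcommand{\sd}{\mathsf d}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\avg}{\operatorname*{avg}}
\newcommand{\step}[2]{\medskip\noindent\underline{Step #1} (#2).}

\begin{document}
\title[The unsmoothed 1-Wasserstein distance in three dimensions]{Limit Distribution Theory for the Unsmoothed 1-Wasserstein Distance in Three Dimensions with Applications}
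\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Null limit distributions for the empirical 1-Wasserstein distance are classical on the line, and are available in higher dimensions after Gaussian smoothing. We remove the smoothing in dimension three, for every distribution $P$ with a positive $C^3$ density $p$ on a convex body. Although $\W(P_n,P)$ has order $n^{-1/3}$, it fluctuates at order $n^{-2/3}$, and the limit is a weighted sum of centered chi-squared variables. Up to a universal constant, the weights are the inverse Neumann eigenvalues of $-p^{-1}\nabla\cdot(p^{2/3}\nabla)$. We also find the Gaussian limit of the Kantorovich potential. As applications, we prove in this setting the validity of the parametric bootstrap for Wasserstein goodness-of-fit tests, conjectured by Hallin, Mordant and Segers, and we show that the minimum Wasserstein estimator is asymptotically normal at rate $n^{-1/2}$.

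\smallskip
\noindent\textbf{Keywords.} goodness-of-fit testing, limit theorems, minimum distance estimation, optimal transport, stochastic homogenization.
\end{abstract}
\maketitle

\section{Introduction}

The 1-Wasserstein distance $\W$ is widely used as a test statistic and as a loss for fitting generative models \cite{ACB,BJGR,HMS}. To calibrate such a test, or to attach error bars to such a fit, one needs the distribution of $\W(P_n,P)$, where $P_n$ is the empirical measure of $n$ independent draws from $P$. On the line it is known \cite{dBGM}. In dimension $d\ge3$ the Lipschitz class is far from Donsker, and $\W(P_n,P)$ is of order $n^{-1/d}$ when $P$ has a regular density.

Sadhu, Goldfeld and Kato \cite{SGK} avoid this difficulty by convolving both measures with a Gaussian kernel. For the smooth distance they obtain a limit distribution, a consistent bootstrap, and limit theorems for minimum distance estimators. They point to the missing limit theory for $\W$ itself as the reason why comparable results were confined to $d=1$. This paper supplies that theory for $d=3$.

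The mechanism differs from the Donsker one. Almost all of the cost is spent at the scale $n^{-1/3}$ of the sample spacing, and this part self-averages. The fluctuations come from a weak macroscopic flow that crosses the microscopic allocation, which conducts it like a random electrical network. As a result $\W$ fluctuates like a quadratic energy.

\subsection{Contributions}
Theorem \ref{thm:limit} gives the limit distribution and asymptotic variance of $\W(P_n,P)$ for a general smooth positive density on a convex body in $\R^3$. Theorem \ref{thm:pot} shows that the Kantorovich potential is asymptotically linear in the empirical process, uniformly over $n^{-1/2}$-perturbations of the target. Two applications follow: the parametric bootstrap is valid for composite goodness-of-fit tests (Theorem \ref{thm:boot}), and the minimum Wasserstein estimator is asymptotically normal at the parametric rate (Theorem \ref{thm:mde}).

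The proof has two parts. The first treats the uniform distribution on a torus. It shows that the potential is flat at large scales, and homogenizes the linearized problem. The second compares the true problem with torus problems on many overlapping balls, through changes of variables that make the density constant. These maps are chosen conformal to first order. The comparison is then accurate on balls of radius almost $n^{-1/12}$, whereas generic maps would allow only $n^{-1/6}$, which is too small for our estimates.

\subsection{Related Works}
First-order asymptotics of the matching cost are due to Dobri\'c and Yukich \cite{DY} for $d\ge3$; see \cite{AGGT} for the recent planar result. Central limit theorems for the cost between different distributions \cite{dBL} degenerate under the null, and the null problem is listed as open in \cite[Section 7, Problem 3]{survey}. Ledoux \cite{Led} proved a limit theorem for $\mathsf W_2^2$ after smoothing, following the linearization proposed in \cite{CLPS}.

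The closest results are those of Feng and Mordant \cite{FM} ($d=2,3,4$) and Feng \cite{Feng} ($d\ge5$), who find the null limit of $\mathsf W_2^2$ for the uniform distribution on the flat torus. Two features of their setting are absent here. First, the quadratic problem linearizes to an explicit Poisson equation, with a regularity theory \cite{GHO} that now covers other strictly convex costs \cite{GKT}. For $\W$ the effective equation has to be produced by homogenization. Second, translation invariance makes the mean of the potential vanish on the torus. For a nonuniform density, this mean could create a dominant linear term, and ruling that out is a main part of the problem. We know of no null limit theorem in the literature for an unsmoothed Wasserstein distance and a nonuniform density with $d\ge2$. Minimum Wasserstein estimators are studied in \cite{BBR,BJGR}; the limit distributions there concern $d=1$.

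We borrow several ideas. The graph Laplacian of a semi-discrete problem is standard \cite{KMT}, and \cite{Feng} uses it to differentiate along a transfer of mass between two atoms, as we do. Optimal couplings of Lebesgue measure and a Poisson process go back to \cite{HS}. From homogenization we take regularity by compactness \cite{AL}, sensitivity estimates \cite{GO}, the homogenization commutator \cite{DGO}, and the passage from a nonlinear problem to its linearization \cite{AFK}.

\section{Background and Preliminaries}

\subsection{Notation}
We write $\nu g=\int g\,d\nu$ and $\GG_n=\sqrt n(P_n-P)$. The average over a set $B$ is $\avg_B$, and $cB$ is the concentric dilate of a ball $B$. We fix a smooth radial probability density $k$ supported in the unit ball and set $k_t=t^{-3}k(\cdot/t)$. Implicit constants in $\lesssim$ do not depend on $n$. An event holds \emph{with overwhelming probability} (w.o.p.) if it fails with probability $O(n^{-q})$ for every $q$.

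\subsection{The 1-Wasserstein Distance}
By Kantorovich--Rubinstein duality, $\W(P_n,Q)$ is the maximum of $(Q-P_n)\varphi$ over 1-Lipschitz $\varphi$. A maximizer is called a \emph{potential}. If $Q$ has a density, there is an optimal map $T$ from $Q$ to $P_n$, and $\varphi(x)=\varphi(Tx)+|x-Tx|$. A \emph{ray} of a 1-Lipschitz function is a segment along which it has slope one.

\subsection{The Effective Operator}
Throughout, $\Omega\subset\R^3$ is a convex body and $P$ has a density $p\in C^3(\Omega)$ with $\min_\Omega p>0$. Let $(u_k)_{k\ge1}$ be an orthonormal basis of the centered functions in $L^2(P)$ consisting of Neumann eigenfunctions,
\[
-\nabla\cdot(p^{2/3}\nabla u_k)=\lambda_k\,p\,u_k .
\]
Then $\lambda_k\gtrsim k^{2/3}$, so $\sum\lambda_k^{-2}<\infty$. On a convex body the Neumann problem with data in $L^2$ has solutions in $H^2$ \cite[Theorem 3.2.1.3]{Gri}, and $H^2\subset W^{1,6}\subset C^{1/2}$. For a finite signed measure $\nu$ of total mass zero we may therefore define
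\[
\K\nu=\sum_k\lambda_k^{-1}(\nu u_k)\,u_k\in L^2(P).
\]
A function $g$ is identified with the measure $g\,dx$.

\section{Limit Distribution Theory for the 1-Wasserstein Distance}

Let $G_1,G_2,\dots$ be independent standard normal variables.

\begin{theorem}[One-sample limit distribution]\label{thm:limit}
There is a universal constant $\kappa\in(0,\infty)$ such that, for all $\Omega$ and $P$ as above,
\[
n^{2/3}\big(\W(P_n,P)-\E\W(P_n,P)\big)\stackrel{d}{\to}\frac1{2\kappa}\sum_{k\ge1}\frac{G_k^2-1}{\lambda_k}.
\]
Moreover, $n^{4/3}\Var\W(P_n,P)\to(2\kappa^2)^{-1}\sum_k\lambda_k^{-2}$.
\end{theorem}

\begin{remark}[The constant]
The number $\kappa$ is the effective conductivity of the network formed by the cells of the optimal allocation of Lebesgue measure to a Poisson process. It is defined in Step 4 of Appendix \ref{app:hom}. Neither application below requires its value.
\end{remark}

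\begin{theorem}[Linearization of the potential]\label{thm:pot}
Fix $M<\infty$. Then
\[
\E\sup_Q\big\|n^{1/6}\varphi_{n,Q}-\kappa^{-1}\K\big(\sqrt n(Q-P_n)\big)\big\|_{L^2(P)}^2\to0,
\]
where $Q$ ranges over distributions on $\Omega$ with $\|dQ/dx-p\|_\infty\le Mn^{-1/2}$, and $\varphi_{n,Q}$ is any potential for $\W(P_n,Q)$ with $P\varphi_{n,Q}=0$.
\end{theorem}

In particular $n^{1/6}\varphi_{n,P}$ converges in distribution in $L^2(P)$ to $\kappa^{-1}\sum\lambda_k^{-1}G_ku_k$. The potential is a subgradient of the convex map $Q\mapsto\W(P_n,Q)$. Integrating Theorem \ref{thm:pot} along a segment gives the following.

\begin{corollary}[Local quadratic expansion]\label{cor:quad}
Uniformly over $g$ with $\int g\,dx=0$ and $\|g\|_\infty\le M$,
\[
n^{2/3}\big(\W(P_n,P+n^{-1/2}g)-\W(P_n,P)\big)=\frac1\kappa\Big(\frac12\int g\,\K g\,dx-\GG_n(\K g)\Big)+o_\PP(1).
\]
\end{corollary}

\section{Applications}

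Let $\{Q_\theta\}_{\theta\in\Theta}$ have densities $q_\theta$ on $\Omega$, where $\Theta\subset\R^{d_0}$ is compact, and let $P=Q_{\theta^*}$ for an interior point $\theta^*$. We assume that $\theta\mapsto q_\theta\in L^\infty(\Omega)$ is continuous and injective, and that it is differentiable at $\theta^*$ with a derivative $\dot q$ whose components are linearly independent.

\subsection{Goodness-of-Fit Testing}
Hallin, Mordant and Segers \cite{HMS} test the model with the statistic $S_n=\W(P_n,Q_{\hat\theta_n})$, and calibrate it by resampling from $Q_{\hat\theta_n}$. They conjecture that this is valid. Let $F_{n,\theta}$ be the distribution function of $S_n$ for samples from $Q_\theta$. We take a regular estimator:
\begin{equation}\label{eq:regular}
\sqrt n(\hat\theta_n-\theta^*)=\GG_n\iota+o_\PP(1),\qquad \iota\in L^2(P)^{d_0},\qquad\int\iota\,\dot q^\top dx=I .
\end{equation}

\begin{theorem}[Parametric bootstrap consistency]\label{thm:boot}
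Under \eqref{eq:regular},
\[
\sup_t|F_{n,\hat\theta_n}(t)-F_{n,\theta^*}(t)|\to0\quad\text{in probability}.
\]
The test that rejects when $S_n$ exceeds the $(1-a)$-quantile of $F_{n,\hat\theta_n}$ has asymptotic size $a$, for every $a\in(0,1)$.
\end{theorem}

\subsection{Minimum Wasserstein Estimation}

\begin{theorem}[Limit distribution of the estimator]\label{thm:mde}
Let $\hat\theta_n$ be measurable and minimize $\theta\mapsto\W(P_n,Q_\theta)$ up to $o_\PP(n^{-2/3})$. Then \eqref{eq:regular} holds with
\[
\iota=H^{-1}\K\dot q,\qquad H=\int\dot q\,(\K\dot q)^\top dx .
\]
In particular $\sqrt n(\hat\theta_n-\theta^*)\stackrel d\to\mathcal N\big(0,P(\iota\iota^\top)\big)$.
\end{theorem}

Thus the slow rate $n^{-1/3}$ of the loss is not inherited by its minimizer.

\section{Proofs of Main Results}

We dilate space by $L=n^{1/3}$ and give each sample point, or \emph{atom}, mass one. Fix a small $\varepsilon>0$ and put $\ell=L^\varepsilon$ and $\Lambda=\log^2L$. We write $A\prec B$ if $A\le\ell^CB$ for large $L$, where $C$ does not depend on $\varepsilon$. Set $r_i=|x-X_i|$ and $t_{ij}=|X_i-X_j|$. The oscillation of $u$ over the atoms in $B(x,\ell^3)$ is $\osc_xu$, and $Z^*(x)=\sup_{B(x,\ell^3)}|Z|$.

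\subsection{The Periodic Reference Problem}

With $\varphi$ the angle around the line $X_iX_j$, we have $dx=t_{ij}^{-1}r_ir_j\,dr_i\,dr_j\,d\varphi$. Hence, for every interval $I$,
\begin{equation}\label{eq:slab}
|\{x:r_i,r_j\le\rho,\ r_j-r_i\in I\}|\le2\pi\rho^3|I|/t_{ij}.
\end{equation}
Let $\cK(x)=1\vee\max(t_{ij}^2t_{jk})^{-1}$, the maximum being over triples of distinct atoms in $B(x,\ell^4)$.

\begin{lemma}[Close atoms]\label{lem:close}
If the sample has bounded intensity, then w.o.p.\ every unit ball contains at most $\Lambda$ atoms, and $|\{\cK>s\}\cap B|\prec s^{-3/2}|B|+1$ for all balls $B$ and all $s\ge1$.
\end{lemma}

\begin{proof}
Poissonize, at the price of a factor $C\sqrt n$ in probability. The expected number of triples near $x$ with $t_{ij}^2t_{jk}<1/s$ is $\prec\int_0^{2\ell^4}(st)^{-3/2}t^2dt\prec s^{-3/2}$. The corresponding events for unit cubes have range of dependence $O(\ell^4)$. Split the cubes into independent families, and use Chernoff's inequality and a union bound.
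\end{proof}

The next proposition concerns $n$ uniform points on $\T=\R^3/L\mathbb Z^3$, with Lebesgue measure as target. Here $\phi$ is the potential, $T$ the optimal map, $J(x)=x-Tx$, and $\gamma=10^{-3}$. The proof occupies the appendices.

\begin{proposition}[Reference estimates]\label{prop:ref}
There are numbers $\kappa_L\to\kappa\in(0,\infty)$ and random vectors $\beta_i\in\R^3$, attached to the atoms, such that the following hold w.o.p.
\begin{enumerate}
\item[(i)] $|\phi(x)-\phi(y)|\le(\ell\vee|x-y|)^{1-\gamma}$, so $|J|\le\ell$. Also $|\phi(x)-\phi(y)|\prec|x-y|^{1/2}$.
\item[(ii)] For dyadic $1\le t\le L/10$, $|k_t*J|\prec t^{-1/2}$ and $|k_t*(J-\kappa_L\nabla\phi)|\prec L^{1/2}t^{-3/2}$.
\item[(iii)] $|\beta_i|\prec L^{1/2}$ and $|\beta_i-\beta_j|\prec1+t_{ij}$.
\item[(iv)] (Linear response.) Let $Z$ be a $C^1$ vector field, $1\le t\le L$ and $\delta\ge0$. Near the support of $Z$, let $\psi$ be $C$-Lipschitz, let $\alpha\asymp1$ with $|\nabla\alpha|\lesssim\delta\wedge L^{-1}$, and let $T'$ be a map into the atoms with $|T'x-x|\lesssim\ell^2$. Put $d_i=1-|\{T'=X_i\}|$. Let $\xi\ge\delta$ be a function such that, whenever $\xi(x)\le1$, we have $\osc_x\psi\le\xi(x)$ and, for all $y,X_k\in B(x,\ell^3)$, both $|d_k|\le\xi(x)$ and
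\[
|y-T'y|+(\phi+\alpha(y)\psi)(T'y)\le|y-X_k|+(\phi+\alpha(y)\psi)(X_k)+\delta|T'y-X_k| .
\]
Then, with $\psi_1=k_1*(\psi\circ T)$,
\begin{multline*}
\Big|\int Z\cdot(T-T')-\kappa_L\int\alpha Z\cdot\nabla\psi_1+\sum_id_i\,Z(X_i)\cdot\beta_i\Big|\\
\prec\frac{L^{1/2}}t\int\big(Z^*+t(\nabla Z)^*\big)\xi+\int Z^*\big(\delta+\xi\wedge\cK\xi^2\big).
\end{multline*}
\end{enumerate}
\end{proposition}

We use (ii) through the identity $k_t*k_t-k_{2t}*k_{2t}=(k_t-k_{2t})*(k_t+k_{2t})$. By telescoping, for a bounded field $F$ and dyadic $\rho$,
\begin{equation}\label{eq:pair}
\Big|\int vF\Big|\lesssim\|v-k_1*v\|_1\|F\|_\infty+\sum_{s,t}\|v-k_s*v\|_1\|k_t*F\|_\infty+\|v\|_1\|k_\rho*F\|_\infty,
\end{equation}
where $s,t\in[1,\rho]$ are dyadic with $1/2\le s/t\le2$.

\subsection{Proof of Theorem \ref{thm:pot}}

Let $\Omega_L=L\Omega$ and $\varrho=p(\cdot/L)$, and let $q$ be the dilated target density, so that $|q-\varrho|\lesssim L^{-3/2}$. Put $f=q\,dx-\sum\delta_{X_i}$. In this subsection $\phi$ and $T$ solve the problem on $\Omega_L$, and objects on the torus carry a hat. Set
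\[
R=L^{0.74},\qquad\delta=R^2/L^2=L^{-0.52}.
\]
Steps 2--4 hold on a single event of overwhelming probability, for all $q$ at once.

\step{1}{Local references}
Let $R(x)=R\wedge(\ell^5\vee\dist(x,\partial\Omega_L)/100)$, so that $\int R(x)^{-1}dx\lesssim L^3/R$. Choose balls $B_a=B(x_a,R_a)$, $R_a=R(x_a)$, such that the $10B_a$ have bounded overlap, and a partition of unity $\chi_a\in C_c^\infty(B_a)$ on $\Omega_L$ with $|\nabla^m\chi_a|\lesssim R_a^{-m}$. Then $\sqrt{\chi_a}$ is $C/R_a$-Lipschitz. Call $a$ \emph{interior} if $\dist(x_a,\partial\Omega_L)\ge100\ell^5$. The \emph{bulk} consists of the points at distance at least $200\ell^5$ from the boundary.

Fix an interior $a$ and take $x_a$ as origin. With $b=\nabla\log\varrho(0)/6$, consider
\[
x\mapsto\varrho(0)^{1/3}\big(x+2(b\cdot x)x-|x|^2b\big).
\]
Its differential is $\varrho(0)^{1/3}\big((1+2b\cdot x)I+2(x\otimes b-b\otimes x)\big)$. So it is conformal up to $O(|x|^2/L^2)$, and it pushes $\varrho$ to a density $\varpi(y)=1+O(|y|^2/L^2)$ with $|\nabla\varpi|\lesssim|y|/L^2$. Compose it with $y\mapsto(\int_0^{y_1}\varpi\,dy_1,y_2,y_3)$. This gives a map $\Psi$ on $5B_a$ with
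\[
\det D\Psi=\varrho,\qquad D\Psi^\top D\Psi=\alpha^2(I+O(\delta)),\qquad\alpha:=\varrho^{1/3},
\]
and $|D^m\Psi|\lesssim L^{1-m}$ for $m\le3$.

Map the atoms in $5B_a$ to $\T$ by $\Psi$, and replace each other atom by an independent uniform point of $\T\setminus\Psi(5B_a)$. The result is a uniform sample of size $n$ on $\T$. Proposition \ref{prop:ref} applies to all these samples simultaneously. On $4B_a$ define
\[
T^a=\Psi^{-1}\hat T\Psi,\qquad\phi^a=\alpha^{-1}\big(\hat\phi\circ\Psi-\hat\phi(\Psi x_a)\big),\qquad\psi^a=\phi-\phi^a .
\]
For the other $a$, put $T^a=\mathrm{id}$, $\phi^a=0$ and $\psi^a=\phi$. Let $\tilde\phi=\sum\chi_a\phi^a$ and $\psi=\phi-\tilde\phi$. By (i), $|\phi^a|\prec R_a^{1/2}$, and
\begin{equation}\label{eq:tilde}
|\tilde\phi(x)-\tilde\phi(y)|\le\tfrac12|x-y|+\ell\quad\text{for all }x,y.
\end{equation}

For interior $a$, each set $\{T^a=X_i\}$ has $\varrho$-mass one. Put $\mathsf D(x,y)=|x-y|+\phi^a(y)$. Since $\ell^CR^{1/2}/L\le\delta$, differentiation shows that
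\begin{equation}\label{eq:conf}
y\mapsto\alpha(x)\mathsf D(x,y)-|\Psi x-\Psi y|-\hat\phi(\Psi y)\quad\text{is $C\delta$-Lipschitz on }B(x,C\ell^4).
\end{equation}
Consequently, for atoms $X_k$ in this ball,
\begin{equation}\label{eq:opt}
\mathsf D(x,T^ax)\le\mathsf D(x,X_k)+C\delta|T^ax-X_k|,
\end{equation}
whereas $Tx$ minimizes $\mathsf D(x,\cdot)+\psi^a$ exactly.

\step{2}{Local stability}
Call $x$ \emph{long} if $|x-Tx|>\ell^2$ and \emph{short} otherwise, and put $\mathsf l(x)=|x-Tx|1_{\rm long}$. For interior $a$ and $x\in2B_a$, let $\xi^a(x)\lesssim\ell^4$ be the oscillation of $\psi^a$ over the atoms in $B(x,\ell^4)$. Let $e^a(x)=\psi^a(T^ax)-\psi^a(Tx)$, and define
\[
\xi(x)=R(x)^{-1/2}+\sum_{a\ \rm interior}\sqrt{\chi_a(x)}\,\xi^a(x).
\]
Moving the argument of $\sqrt{\chi_a}$ by $O(\ell^4)$ changes it by $\prec1/R_a$. Such errors are absorbed by the first term of $\xi$, as is $\delta$.

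If $y\in B(x,1)$ is short with $T^ay=X_i$ and $Ty=X_j$, then $-C\delta t_{ij}\le\mathsf D(y,X_j)-\mathsf D(y,X_i)\le e^a(y)\le\xi^a(x)$. With \eqref{eq:slab}, this gives
\begin{equation}\label{eq:short}
e^a\ge-C\delta|T-T^a|\ \text{ at short points},\qquad\int_{B(x,1)}|T-T^a|1_{\rm short}\prec\xi^a(x)+\delta .
\end{equation}
Conversely, with $B'=B(x,2\ell^4)$, we claim that
\begin{equation}\label{eq:coerc}
\xi^a(x)^2\prec\delta^2+\int_{B'}\big(e^a_+1_{\rm short}+1_{\rm long}\big).
\end{equation}
The function $\psi^a\circ T^a$ takes $O(\ell^{12})$ values on $B'$. So there is a gap of size $g=c\,\ell^{-12}\xi^a(x)$ in its values that splits $B'$ into an upper set and a lower set, each containing a whole cell. By the relative isoperimetric inequality, the points $y$ of the upper set within distance $g/4$ of a point $y'$ of the lower set have volume $\gtrsim g$. If such a $y$ is short, the minimality of $Ty$, and \eqref{eq:opt} at $y'$, give
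\[
\psi^a(Ty)\le\psi^a(T^ay')+2|y-y'|+C\delta\ell^2 .
\]
Hence $e^a(y)\ge g/2-C\delta\ell^2$, and \eqref{eq:coerc} follows.

For $x$ in the bulk put $g_a(y)=(\chi_a(y)-\chi_a(x))\phi^a(y)$. Near $x$ we have $\psi=\sum\chi_a(x)\psi^a-\sum g_a$, and the Lipschitz constant of $g_a$ is $\prec R_a^{-1/2}(\sqrt{\chi_a(x)}+1/R_a)$. So $\osc_x\psi\prec\xi(x)$. Outside the bulk, $1\prec\xi$. Every bulk point is within $C\ell$ of an atom. Chaining along a segment and applying (i) to $\tilde\phi$, we get
\begin{equation}\label{eq:mod}
|\phi(x)-\phi(y)|\prec|x-y|^{1/2}+\int_{[x,y]}\xi\qquad\text{for }|x-y|\le5R(x).
\end{equation}
Let $\bar\phi_a$ be the mean of $\phi$ on $B_a\cap\Omega_L$. Averaging \eqref{eq:mod} gives, for overlapping balls,
\begin{equation}\label{eq:poinc}
|\bar\phi_a-\bar\phi_b|+\avg_{B_a}|\phi-\bar\phi_a|\prec R_a\avg_{5B_a}\xi,\qquad\int_{B_a}|\phi-\bar\phi_a|^2\prec R_a^2\int_{B_a}\xi^2 .
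\end{equation}

\step{3}{Energy estimate}
We prove that
\begin{equation}\label{eq:energy}
\int\xi^2+\int\mathsf l\prec L^3/R .
\end{equation}
Define
\[
I(x)=\sum_a\big[\chi_a(x)\phi(T^ax)-(\chi_a\phi^a)(T^ax)\big]-\psi(Tx).
\]
By \eqref{eq:tilde}, $I(x)\ge\psi(x)-\psi(Tx)-C\ell\ge\frac12|x-Tx|-C\ell$. At short bulk points,
\[
I(x)=\sum_a\chi_a(x)e^a(x)+\sum_a\big(g_a(Tx)-g_a(T^ax)\big).
\]
The complement of the bulk has volume $\prec L^2$. So \eqref{eq:short} and \eqref{eq:coerc} give
\begin{equation}\label{eq:lower}
\int\xi^2+\int\mathsf l\prec\Big(\int qI\Big)_++\int R(x)^{-1/2}\xi .
\end{equation}

On the other hand, $\int q\,\psi(Tx)\,dx=\sum_i\psi(X_i)$. Therefore $\int qI=\langle\bar\phi,f\rangle+\sum_aE_a$, where $\bar\phi=\sum\bar\phi_a\chi_a$ and
\[
E_a=\int q\big[\chi_a(x)(\phi(T^ax)-\bar\phi_a)-(\chi_a\phi^a)(T^ax)\big]dx-\sum_i\big(\chi_a(\psi^a-\bar\phi_a)\big)(X_i).
\]
If $a$ is not interior, then $|E_a|\prec1$. If it is, replacing $q$ by $\varrho$ costs $O(L^{-3/2}R_a^4)=O(R_a^2)$. Since $T^a$ carries $\varrho$ to the atoms,
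\begin{align*}
E_a&=\int\varrho\,(\chi_a(x)-\chi_a(T^ax))(\phi(T^ax)-\bar\phi_a)\,dx+O(R_a^2)\\
&=\int v\cdot\hat J\,d\hat x+O(\ell^CR_a^2),
\end{align*}
where $v=(\phi-\bar\phi_a)\nabla\chi_a$ is computed in the coordinates $\hat x=\Psi x$. By \eqref{eq:mod}, $\|v-k_t*v\|_1\prec R_a^2t^{1/2}+tR_a^{-1}\int_{5B_a}\xi$ for $t\lesssim R_a$, and $\|v\|_1$ obeys the same bound with $t=R_a$. So \eqref{eq:pair} and (ii) give $|E_a|\prec R_a^{-1/2}\int_{5B_a}\xi$.

On the convex set $\Omega_L$, Taylor's formula gives $\bar\phi(z)-\avg\bar\phi=\int N(z,y)\cdot\nabla\bar\phi(y)\,dy$ with a deterministic kernel $|N|\lesssim|z-y|^{-2}$. Since $\nabla\bar\phi=\sum_{a,b}(\bar\phi_a-\bar\phi_b)\chi_b\nabla\chi_a$, we obtain
\[
\langle\bar\phi,f\rangle=\sum_{a,b}(\bar\phi_a-\bar\phi_b)\langle N_{ab},f\rangle,\qquad|N_{ab}(z)|\lesssim R_a^2(R_a+|z-x_a|)^{-2},
\]
with deterministic $N_{ab}$. Bernstein's inequality and $|q-\varrho|\lesssim L^{-3/2}$ give $|\langle N_{ab},f\rangle|\prec R_a^{3/2}$ w.o.p. With \eqref{eq:poinc}, we conclude that $|\int qI|\prec\int R(x)^{-1/2}\xi$. Now \eqref{eq:lower} and the Cauchy--Schwarz inequality prove \eqref{eq:energy}.

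\step{4}{The effective equation}
Let $\zeta$ be smooth. Suppose that $R^{m-1}|\nabla^m\zeta|\le A(x)$ on $B(x,10R)$ for $m=1,2,3$, where $A$ is constant on the cubes of a grid of side $R$ and $\avg A^6\lesssim1$. In particular $A\lesssim(L/R)^{1/2}$. We claim that
\begin{equation}\label{eq:weak}
\Big|\langle\zeta,f\rangle-\kappa_L\int\varrho^{2/3}\nabla\zeta\cdot\nabla\phi\Big|\prec L^{3-0.52}.
\end{equation}
Write $\langle\zeta,f\rangle=\int q(\zeta(x)-\zeta(Tx))\,dx$ and insert the partition of unity in both terms. Long points contribute at most $C\|A\|_\infty\int\mathsf l$. At short points we may replace $q$ by $\varrho$.

For interior $a$, work in the coordinates $\hat x$. Put $Z=\chi_a\nabla\zeta$, and let $T'=\Psi T\Psi^{-1}$ at short points and $T'=\hat T$ at long points. Up to long points and an error $\prec\delta\int_{B_a}A$, the contribution of $a$ to \eqref{eq:weak} is
\begin{equation}\label{eq:split}
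\int Z\cdot(\hat J-\kappa_L\nabla\hat\phi)+\Big(\int Z\cdot(\hat T-T')-\kappa_L\int\alpha Z\cdot\nabla\psi^a\Big).
\end{equation}
Suppose first that $R_a\ge L^{1/2}$. By \eqref{eq:pair} and (ii), the first term is $\prec L^{1/2}R_a^{-3/2}\int_{B_a}A$. To the second we apply (iv), with $t=R_a$ and with $C\delta$ and $\xi^a+C\delta$ in place of $\delta$ and $\xi$. Its hypotheses hold for the following reason. If $\xi^a(x)\le1$, then by (i) $\phi$ oscillates by $o(\ell^2)$ on every segment of length $\ell^2$ in $B(x,\ell^4/2)$. So no long ray starts or ends near $x$, the defects there are $O(L^{-3/2})$, and \eqref{eq:conf} gives the required inequality.

Replacing $\psi_1$ by $\psi^a$ in (iv) costs $\prec R_a^{-1}\int_{B_a}A$. Extend $\mathsf v=Z\cdot\beta$ by zero to all atoms. Then
\[
\sum_id_i\mathsf v(X_i)=\int_{\rm long}\varrho\big(\mathsf v(Tx)-\mathsf v(T^ax)\big)+\int(q-\varrho)\,\mathsf v(Tx).
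\]
By (iii), $|\mathsf v|\prec AL^{1/2}$ and $|\mathsf v(y)-\mathsf v(y')|\prec\|A\|_\infty(1+|y-y'|)$. Each long ray involves $O(1)$ indices $a$. So these sums total $\prec\|A\|_\infty\int\mathsf l+L^2$.

If $R_a<L^{1/2}$, we bound the two terms of \eqref{eq:weak} separately. The first is treated by (ii), \eqref{eq:pair} and \eqref{eq:short}, and the second by an integration by parts and \eqref{eq:poinc}. Both are $\prec\int_{5B_a}A\xi$. For non-interior $a$ this bound is trivial.

Altogether, $L^{-3}$ times the left side of \eqref{eq:weak} is
\[
\prec\delta+\|A\|_\infty\avg\mathsf l+\avg\Big[A\,\xi\Big(1\wedge\frac{L^{1/2}}{R(x)}\Big)\Big]+\avg\big[A(\xi\wedge\cK\xi^2)\big],
\]
where $\cK$ now refers to the original sample. By \eqref{eq:energy}, the second term is $\prec L^{0.13-0.74}$. By H\"older's inequality with exponents $6,2,3$, the third is $\prec R^{-1/2}L^{-1/6}\le L^{-0.53}$. For the last, put $s=R^{2/7}$ and use
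\[
A(\xi\wedge\cK\xi^2)\le s\xi^2+A\xi\,1\{\cK>s/A\}.
\]
Lemma \ref{lem:close} bounds its average by $\ell^C\big(s/R+R^{-1/2}s^{-3/4}(\avg A^{7/2})^{1/2}\big)\prec R^{-5/7}\le L^{-0.52}$. This proves \eqref{eq:weak}.

\step{5}{Duality}
Norms are now taken with respect to normalized Lebesgue measure. For $g$ with mean zero and $\|g\|_2=1$, let $\zeta^0$ solve $-\nabla\cdot(\varrho^{2/3}\nabla\zeta^0)=g$ with Neumann conditions. Extend it beyond $\Omega_L$, linearly in $g$, with $\|\nabla^2\zeta^0\|_2\lesssim1$ and $\|\nabla\zeta^0\|_6\lesssim L$. Put $\zeta=k_R*\zeta^0$. By the maximal inequality, \eqref{eq:weak} applies to $\zeta/L$.

Split $\phi=\phi^\sharp+\phi^\flat$, where $\phi^\flat=\sum_{a\ \rm interior}\chi_a(\phi-\bar\phi_a)$ vanishes near the boundary. By \eqref{eq:poinc} and \eqref{eq:energy}, $\|\phi^\flat\|_2\prec R^{1/2}$ and $\|\nabla\phi^\sharp\|_2\prec R^{-1/2}$. Since $\|\nabla(\zeta-\zeta^0)\|_2\lesssim R$, integrating by parts in the term with $\phi^\flat$ gives $|\avg\varrho^{2/3}\nabla\phi\cdot\nabla(\zeta-\zeta^0)|\prec R^{1/2}$. Thus
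\[
\big|\kappa_L\avg(\phi g)-L^{-3}\langle\zeta^0,f\rangle\big|\le\ell^CL^{0.48}+L^{-3}|\langle\zeta-\zeta^0,f\rangle| .
\]
Morrey's inequality gives $\|\zeta-\zeta^0\|_\infty\lesssim R^{1/2}L^{3/2}$. The sample part of $g\mapsto\langle\zeta-\zeta^0,f\rangle$ is a sum of $n$ independent centered vectors in a Hilbert space. Hence the supremum of the last term over $g$ and $q$ has second moment $O(R)$.

Finally, $L^{-3}\langle\zeta^0,f\rangle=L^{1/2}\avg\big[g\,\K(\sqrt n(Q-P_n))(\cdot/L)\big]$ and $\phi=L\varphi_{n,Q}(\cdot/L)$. Take $\varepsilon$ small, take the supremum over $g$, and use $\kappa_L\to\kappa$. Off the good event all quantities are polynomially bounded, so the theorem follows.\qed

\subsection{Proof of Theorem \ref{thm:limit}}
We return to the original scale. Let
\[
U_m=\frac1{2\kappa}\sum_{k\le m}\frac{(\GG_nu_k)^2}{\lambda_k},\qquad Y=n^{1/6}\varphi_{n,P}+\frac1\kappa\sum_{k\le m}\frac{\GG_nu_k}{\lambda_k}u_k,
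\]
and $V=n^{2/3}\W(P_n,P)-U_m$. Primes denote the replacement of $X_1$ by an independent copy $X_1'$. By duality, $n(\W'-\W)$ lies between $\varphi(X_1)-\varphi(X_1')$ and $\varphi'(X_1)-\varphi'(X_1')$. Expanding $U_m'-U_m$, we find
\[
|V'-V|\le n^{-1/2}\big(|Y(X_1)|+|Y(X_1')|+|Y'(X_1)|+|Y'(X_1')|\big)+O_m(1/n).
\]
The Efron--Stein inequality gives $\Var V\lesssim\E(PY^2+P_nY^2)+o(1)$. Balls of radius $n^{-1/4}$ centered in $\Omega$ satisfy $P_n(B)\lesssim P(B)$ w.o.p. The oscillation of $Y$ on them tends to zero uniformly, in mean square. So $\E P_nY^2\lesssim\E PY^2+o(1)$, and Theorem \ref{thm:pot} yields
\begin{equation}\label{eq:trunc}
\limsup_n\Var\big(n^{2/3}\W(P_n,P)-U_m\big)\lesssim\sum_{k>m}\lambda_k^{-2}.
\end{equation}
The central limit theorem applies to $U_m$, with convergence of moments. Let $m\to\infty$.\qed

\subsection{Proofs of Theorems \ref{thm:boot} and \ref{thm:mde}}

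\begin{proof}[Proof of Theorem \ref{thm:boot}]
Let $G$ be the $P$-Brownian bridge, with $G_k=G(u_k)$. By \eqref{eq:trunc} and Corollary \ref{cor:quad}, $n^{2/3}(S_n-\E\W(P_n,P))$ converges under $P$ to
\[
S(G)=\frac1{2\kappa}\sum_k\frac{(G_k-G(\iota)\cdot\int u_k\dot q\,dx)^2-1}{\lambda_k},
\]
jointly with $\GG_n(\dot q/p)$. This is a nonconstant quadratic polynomial in Gaussian variables, so its law has no atoms.

The model is differentiable in quadratic mean at $\theta^*$. Let $\theta_n=\theta^*+t_n/\sqrt n$ with $t_n\to t$. By Le Cam's third lemma \cite[Theorem 6.6]{vdV} and the Cameron--Martin formula, the limit under $Q_{\theta_n}$, with the same centering, is obtained by adding $t\cdot\int u\dot q\,dx$ to each $G(u)$. This adds $t$ to $G(\iota)$ and leaves $S(G)$ unchanged. By P\'olya's theorem, $\|F_{n,\theta}-F_{n,\theta^*}\|_\infty\to0$ uniformly over $\sqrt n|\theta-\theta^*|\le M$. Both claims follow, since $\sqrt n(\hat\theta_n-\theta^*)$ is tight.
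\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:mde}]
The matrix $H$ is positive definite. Since $\W(P,Q_{\hat\theta_n})\le2\W(P_n,P)+o_\PP(1)$, the estimator is consistent. Let $\Delta(Q)=n^{2/3}(\W(P_n,Q)-\W(P_n,P))$. If $\theta$ is close to $\theta^*$ and $s=M/(\sqrt n|\theta-\theta^*|)\le1$, Corollary \ref{cor:quad} gives
\[
\Delta\big(P+s(Q_\theta-P)\big)\ge cM^2-CM\|\K\GG_n\|_{L^2(P)}-o_\PP(1),
\]
uniformly in $\theta$. For large $M$ this exceeds one with probability close to one. By convexity, $\Delta(Q_\theta)\ge1$ on the same event. So $\sqrt n(\hat\theta_n-\theta^*)$ is tight. On compact sets of $t$, we have $\kappa\Delta(Q_{\theta^*+t/\sqrt n})=\frac12t^\top Ht-t\cdot\GG_n(\K\dot q)+o_\PP(1)$, which identifies the minimizer.
\end{proof}

\section{Concluding Remarks and Future Directions}

For smooth positive densities on convex bodies in $\R^3$, the unsmoothed distance supports the one-sample inference for which smoothing had been introduced. We have not treated other dimensions, where the balance of scales in the proof of Theorem \ref{thm:pot} changes, nor densities that vanish or have unbounded support. We also do not treat the two-sample statistic $\W(P_n,Q_m)$. Its dual problem is piecewise linear, so the conductances used here have no direct analogue. Finally, we have no numerical value for $\kappa$.

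\appendix
\section{Cells and Conductances}\label{app:cells}

From now on we work on $\T$, lifting to $\R^3$ when convenient. Let $\eta=\sum m_i\delta_{X_i}$ have distinct atoms, masses $m_i\in(0,1]$ and total mass $n$, and let $f=dx-\eta$.

\subsection{Geometry}
Put $w_i=\phi(X_i)$ and $N_{ij}=t_{ij}^2-(w_i-w_j)^2$. By optimality, $\phi=\min_i(w_i+r_i)$, and the \emph{cell} $V_i=\{\phi=w_i+r_i\}$ has volume at least $m_i$. So $N_{ij}>0$, since otherwise a cell would lie in a line. Hence cells overlap in null sets and $|V_i|=m_i$. The cell $V_i$ is star-shaped about $X_i$, with radial function $\rho_i$ given by
\begin{equation}\label{eq:polar}
1/\rho_i(\omega)=\max_jA_j(\omega),\qquad A_j(\omega)=2\big(w_i-w_j+\omega\cdot(X_j-X_i)\big)/N_{ij}.
\end{equation}
For the affine function $A_j-A_k$, the squared length of the linear part minus the squared constant term equals $4N_{jk}/(N_{ij}N_{ik})>0$. So ties in \eqref{eq:polar} are null. Let $e_i=\nabla r_i$, and on the face $\Gamma_{ij}=V_i\cap V_j$ define the measure
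\begin{equation}\label{eq:c}
\cc=\frac{dS}{|e_i-e_j|}=\frac{r_ir_j}{t_{ij}}\,dr_i\,d\varphi=\frac{2r_i^3r_j}{N_{ij}}\,d\omega,\qquad c_{ij}=\cc(\Gamma_{ij}).
\end{equation}
By \eqref{eq:polar}, $|V_i|$ is a $C^1$ function of $w$ with $\partial|V_i|/\partial w_j=c_{ij}$ for $j\ne i$, and the faces with their measures depend continuously on $w$. If both cells have radius at most $\rho$, then $c_{ij}\le2\pi\rho^3/t_{ij}$.

We identify a function $u$ on the atoms with $u\circ T$. On $\Gamma_{ij}$ write $[u]=u_j-u_i$ and $\{u\}=(u_i+u_j)/2$, so that $[uv]=\{u\}[v]+\{v\}[u]$. The gradient, flux and energy of $u$ are
\[
Du=-[u][e]\,\cc,\qquad\mathcal Ju=[u][T]\,\cc,\qquad\cE(u;B)=\int_B[u]^2d\cc .
\]
Let $\mathcal Lu(i)=\sum_jc_{ij}(u_i-u_j)$. We call $u$ \emph{harmonic} in $B$ if $\mathcal Lu$ vanishes at the atoms of $B$.

The measure $\mu=|[e]|^2\cc$ equals $2\rho_i^2d\omega$ on $\partial V_i$, and $|Du|(B)^2\le\mu(B)\cE(u;B)$. In particular the kernel of $\mathcal L$ consists of the constants. If the cells meeting $B(x,9\rho)$ have radius at most $\rho$, where $\rho\ge1$, the $L^1$ Poincar\'e inequality gives
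\begin{equation}\label{eq:crude}
|u_i-u_j|\lesssim\rho\,\mu(B(x,9\rho))^{1/2}\cE(u;B(x,9\rho))^{1/2}
\end{equation}
for unit cells meeting $B(x,\rho)$. By the maximum principle, the same holds if at most two cells have smaller volume and $u$ is harmonic at them.

\subsection{Transport density}
Let $\sigma=(\rho_i^3-r_i^3)/(3r_i^2)\ge\rho_i-r_i$ on $V_i$. Polar coordinates give $\langle v,f\rangle=\int\sigma\nabla v\cdot\nabla\phi$ for Lipschitz $v$. As $|\nabla\phi|=1$ a.e., every 1-Lipschitz $v$ satisfies
\begin{equation}\label{eq:mono}
\nabla(\phi-v)\cdot\nabla\phi\ge\tfrac12|\nabla(\phi-v)|^2,\qquad\langle\phi-v,f\rangle\ge\tfrac12\int\sigma|\nabla(\phi-v)|^2 .
\end{equation}
So $\phi$ is unique up to constants. Assume that unit balls contain $O(\Lambda)$ atoms. Testing the identity $\Delta\phi=2/|x-Tx|-\mu$ against a cutoff gives $\mu(B(x,3))\lesssim\Lambda$. Since $\sigma\ge\rho_i-r_i$, we get, for unit cubes $Q$ and $\tau>0$,
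\begin{equation}\label{eq:cubic}
|\{\sigma<\tau\}\cap Q|\lesssim\Lambda\tau,\qquad\Big(\int_Q|\nabla v|\Big)^3\lesssim\Lambda^2\int_Q\sigma|\nabla v|^2\quad\text{if }|\nabla v|\le2.
\end{equation}
The second bound follows by optimizing $\tau$ in $|\nabla v|\le2\cdot1_{\{\sigma<\tau\}}+\tau+\tau^{-2}\sigma|\nabla v|^2$.

\subsection{Moving an atom}
Let $\eta^s=\eta+s(\delta_{z'}-\delta_z)$ for $0\le s\le1$, where $z$ is an atom of the sample $\eta$ and $z'$ is not. We call these the \emph{perturbations} of $\eta$. By the implicit function theorem, their potentials satisfy
\begin{equation}\label{eq:move}
\phi^1-\phi=\int_0^1u^s\,ds+\text{const},\qquad\mathcal L^su^s=1_z-1_{z'}.
\end{equation}
Continuity at $s=0,1$ follows from uniqueness. For $\psi=\phi^s-\phi$, \eqref{eq:mono} gives $\int\sigma|\nabla\psi|^2\le2\osc\psi$. By \eqref{eq:cubic} and the embedding of $W^{1,3}$, applied to $k_1*\psi$, we have $\osc\psi\lesssim1+(\log L)^{2/3}(\Lambda^2\osc\psi)^{1/3}$. Hence
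\begin{equation}\label{eq:pert}
\osc\psi+\int\sigma|\nabla\psi|^2\lesssim\Lambda^2 .
\end{equation}

\subsection{Two local lemmas}
Here we assume that all masses equal one, that unit balls contain $O(\Lambda)$ atoms, and that the first bound of Proposition \ref{prop:ref}(i) holds.

\begin{lemma}[Acyclic flows]\label{lem:acyclic}
Consider a flow between atoms near $x$, along edges of length $O(\ell^2)$, that runs only from higher to lower values of some function. If its divergence at each atom, and its value on each edge of length at least $1/\ell$, are $\prec\xi$, then its value on every edge is $\prec\xi$.
\end{lemma}

\begin{proof}
Join atoms at distance less than $1/\ell$. The clusters have $O(\Lambda)$ atoms and diameter less than one. The flow has no cycles, so an edge inside a cluster carries at most the inflow into the cluster plus the total absolute divergence there.
\end{proof}

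\begin{lemma}[Stability of conductances]\label{lem:stab}
Let $|w'-w|\le\xi$ on $B(x,\ell^3)$, where $\cK(x)\xi\le\ell^{-C}$ with $C$ large. For atoms within $O(\ell^2)$ of $x$, with $\psi=w'-w$,
\[
|c_{ij}'-c_{ij}|\prec\cK(x)\xi,\qquad\big||V_i\cap V_j'|-c_{ij}(\psi_i-\psi_j)_+\big|\prec\cK(x)\xi^2\quad(i\ne j).
\]
\end{lemma}

\begin{proof}
The cell $V_i$ has volume one and lies in $\{w_i-w_j\le r_j-r_i\le t_{ij}\}$. So \eqref{eq:slab} gives $t_{ij}^2\prec N_{ij}$ for all nearby pairs. This persists between $w$ and $w'$, and the cells keep radius at most $2\ell$.

Let $g_k=r_k+w_k-r_i-w_i$. The face $\Gamma_{ij}$ is the part of the sheet $\{g_j=0\}$ on which all $g_k\ge0$. On this sheet, $g_k(2r_k-g_k)=N_{ik}r_i(A_j-A_k)$. So $|g_k|\le\tau\le1$ forces $r_i\le a/|A_j-A_k|$ with $a\prec\tau/N_{ik}$. A linear function on the unit sphere of $\R^3$ is uniformly distributed. Integrating $(2\ell\wedge a/|A_j-A_k|)^3$ in the last form of \eqref{eq:c}, we obtain
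\begin{equation}\label{eq:triple}
\cc\big(\{|g_k|\le\tau,\ r_i\le2\ell\}\big)\prec\frac{\tau}{(N_{ij}N_{ik}N_{jk})^{1/2}}\prec\frac{\tau}{t_{ij}t_{ik}t_{jk}}.
\end{equation}
For $\tau>1$ this follows from $\cc(\{r_i\le2\ell\})\prec1/t_{ij}$.

Now parametrize the sheet by the component $x_\perp$ orthogonal to the axis $X_iX_j$. With $b=w_i-w_j$ and $t=t_{ij}$,
\[
\Sigma:=r_i+r_j=t\sqrt{1+4|x_\perp|^2/N_{ij}},\qquad x_\parallel=-\frac{b\Sigma}{2t},\qquad\cc=\frac{2t\,r_ir_j}{N_{ij}\Sigma}\,dx_\perp,
\]
where $x_\parallel$ is measured from the midpoint. Note that $\Sigma\prec r_i\wedge r_j$. Passing from $w$ to $w'$ at fixed $x_\perp$ changes the density by a relative amount $\prec\xi/t$, and moves the point by $\prec\xi r_i/t$. Since $|\nabla(r_k-r_i)|\le2t_{ik}/r_i$, it changes $g_k$ by $\prec\xi(1+t_{ik}/t)$. With \eqref{eq:triple}, this proves the first claim.

For the second, slice $V_i\cap V_j'$ along $\{g_j=s\}$, $0\le s\le\psi_i-\psi_j$. Each slice is the face $\Gamma_{ij}$ for the weights $w_j-s$ and $w_k-(s+\psi_j-\psi_k)_+$, $k\ne i,j$. Apply the coarea formula and the first claim.
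\end{proof}

\section{Flatness of the Potential}\label{app:flat}

Let $\eta$ now be the uniform sample. If $H$ depends only on the atoms in a set $S$, and changes by at most $b$ when an atom is added or removed, then Freedman's inequality \cite{Fre} gives
\begin{equation}\label{eq:freedman}
\PP\big(|H-\E H|>Cb(\sqrt{|S|t}+t)\big)\le2e^{-t}.
\end{equation}
Let $\mathsf G$ be the Green function of $-\Delta$ on $\T$. By Bernstein's inequality, $\|\nabla\mathsf G*k_1*\eta\|_\infty\le\Lambda$ w.o.p. Splitting $v=k_1*v+(v-k_1*v)$, we see that w.o.p., for all Lipschitz $v$,
\begin{equation}\label{eq:noise}
|\langle v,f\rangle|\lesssim\Lambda\int\mathrm{Lip}(v;B(x,2))\,dx .
\end{equation}

\begin{lemma}[Flatness]\label{lem:flat}
There is $A<\infty$ such that w.o.p., for $\eta$ and all its perturbations, the potential oscillates by at most $\rho^{1-\gamma}$ on every ball of radius $\rho\ge\Lambda^A$.
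\end{lemma}

\begin{proof}
By \eqref{eq:pert} it suffices to treat $\eta$, with a slightly better exponent.

\step{1}{Local problems}
For a ball $B\subset\T$, possibly all of $\T$, a number $m>0$ and a 1-Lipschitz $g$, let $u=u[g]$ maximize $\langle u-g,f\rangle-\frac m2\int(u-g)^2$ among 1-Lipschitz functions equal to $g$ off $B$. Every admissible $v$ satisfies
\begin{equation}\label{eq:vi}
\langle v-u,f\rangle\le m\int(u-g)(v-u).
\end{equation}
Clearly $u[\phi]=\phi$. For two solutions $u,u'$, we test \eqref{eq:vi} with $u-\vartheta$ and $u'+\vartheta$, and add. Taking $\vartheta=(u-u'-\sup_B|g-g'|)_+1_B$ gives
\begin{equation}\label{eq:contr}
\sup_B|u[g]-u[g']|\le\sup_B|g-g'| .
\end{equation}
If instead the two configurations differ by one atom, take for $\vartheta$ the truncation of $u-u'$ to $[-t,t]$ and let $t\to0$. This gives $m\int|u-u'|\le1$.

Fix $r\ge\Lambda^{4000}$ and put $\tau=r^{-1/40}$, $m=\tau^2/r^2$ and $B=B(x_0,4r\tau^{-3})$. We only use $r$ with $r\tau\le L$. For deterministic $g$, let $Sg(x_0)=\E(k_{r\tau}*u[g])(x_0)$. By stationarity and \eqref{eq:contr},
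\[
\mathrm{Lip}(Sg)\le\mathrm{Lip}(g).
\]
Modulo constants, the 1-Lipschitz functions on $B$ have an $r\tau$-net of log-cardinality $O(\tau^{-12})$. Apply \eqref{eq:freedman} with $b=Cm^{-1}(r\tau)^{-3}$ and $t=C\tau^{-12}$. The deviation is $O(r^{1/2}\tau^{-15.5})=O(r\tau)$. So w.o.p., for all $g$ and all $x_0$ in a unit net,
\begin{equation}\label{eq:S}
|u[g](x_0)-Sg(x_0)|\lesssim r\tau .
\end{equation}

\step{2}{Comparison}
Suppose that $g=k_r*\phi$ is $\frac12$-Lipschitz, and let $u=u[g]$. Then $|\phi-g|\le r$, and $|\phi-u|\le r$ by \eqref{eq:contr}. We show that
\begin{equation}\label{eq:improve}
|\phi-u|(x_0)\le2r\tau^{1/4}.
\end{equation}
The functions
\[
\phi_-=\phi-2\tau^3(\phi-g)-\tau^3|x-x_0|,\qquad u_+=u-2\tau^3(u-g)+\tau^3|x-x_0|
\]
are 1-Lipschitz. Put $a=\phi_--u$ and $b=\phi-u_+$. Both are at most $2r$, and are negative outside $\frac12B$. Moreover $|a-b|\le6\tau^3r$ and $|\nabla(a-b)|\le6\tau^3$. Let $N=300$ and $\mathbf a=a_++\tau^3r$. The function $\mathbf a$ varies by a bounded factor on balls of bounded radius.

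Test \eqref{eq:vi} with $u\vee(\phi_--t)$ and integrate against $t^{N-2}dt$ over $t>0$. Using also \eqref{eq:mono}, we get
\[
\langle a_+^N,f\rangle\le m\int(u-g)a_+^N,\qquad\langle b_+^N,f\rangle\ge\frac N2\int\sigma b_+^{N-1}|\nabla b|^2 .
\]
By \eqref{eq:noise}, the two left sides differ by $O(\Lambda\tau^3r\int_B\mathbf a^{N-2})$. Also $u-g\le(\phi-g)-a+2\tau^3r$. Replacing $a_+^N$ by $b_+^N$ in the term with $\phi-g$ causes a smaller error. Hence
\[
\frac N2\int\sigma b_+^{N-1}|\nabla b|^2+m\int a_+^{N+1}\le m\int(\phi-g)b_+^N+C\Lambda\tau^3r\int_B\mathbf a^{N-2}.
\]
Since $k$ is even, $|\int(\phi-k_r*\phi)v|\le r^2\|\nabla v\|_1$. So the first term on the right is at most $N\tau^2\int b_+^{N-1}|\nabla b|$. On $\{\sigma\ge\tau\}$ use $\tau^2|\nabla b|\le\frac12\sigma|\nabla b|^2+\tau^3$, and on $\{\sigma<\tau\}$ use \eqref{eq:cubic}. We obtain $\int_B\mathbf a^{N+1}\lesssim\Lambda\tau r^3\int_B\mathbf a^{N-2}$. As $\Lambda\le\tau^{-1/100}$, H\"older's inequality gives
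\[
\avg_B\mathbf a^{N+1}\lesssim(r\tau^{0.33})^{N+1}.
\]
If $a(x_0)\ge r\tau^{1/4}$, the Lipschitz bound makes the left side $\gtrsim\tau^{12}(r\tau^{1/4})^{N+1}$, a contradiction. This bounds $(\phi-u)(x_0)$ from above. The argument is unchanged when $\phi,u,g,f$ all change sign, so \eqref{eq:improve} follows.

\step{3}{Iteration}
Suppose $\phi$ is within $\Delta$ of a $\lambda$-Lipschitz function, with $\lambda\le1/4$. Let $c=1/400$ and $r=\Delta^{1+c}$. Then $g=k_r*\phi$ is $(\lambda+C\Delta^{-c})$-Lipschitz. By \eqref{eq:S} and \eqref{eq:improve}, $\phi$ is within $Cr^{1-1/160}\le\Delta^{1-c}$ of $Sg$, which has the same Lipschitz bound.

Start from $\Delta_0=L$ and $\lambda=0$, and iterate with $\Delta_{j+1}=\Delta_j^{1-c}$ as long as $\Delta_j\ge\Lambda^{4000}$. These radii are deterministic, so \eqref{eq:S} holds for all of them. At stage $j$ the Lipschitz constant is $O(\Delta_{j-1}^{-c})$. Choosing $j$ with $\Delta_j\le\rho^{1-c}<\Delta_{j-1}$ bounds the oscillation by $C\rho^{1-c(1-c)}$.
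\end{proof}

\section{Homogenization of the Cell Network}\label{app:hom}

\begin{lemma}[Large-scale regularity]\label{lem:reg}
There is $\kappa\in(0,\infty)$ such that the following hold w.o.p., for $\eta$ and all its perturbations.
\begin{enumerate}
\item[(a)] If $u$ is harmonic in $B(x,\rho)$, with $\ell^4\le\rho\le L/10$, then $(\osc_xu)^2\prec\rho^{-3}\cE(u;B(x,\rho))$.
\item[(b)] $\int|[T]|^2d\cc\lesssim L^3$. If $u$ is harmonic on the universal cover and has periodic increments, then $|\int_\T(\mathcal Ju-\kappa Du)|\le\epsilon L^{3/2}\cE(u;\T)^{1/2}$, for any $\epsilon>0$ fixed in advance.
\end{enumerate}
\end{lemma}

\begin{proof}
\step{1}{Finite-range approximation}
Let $u^y$ solve the local problem of Appendix \ref{app:flat} with $g=0$, $B=B(y,\rho)$ and $m=\rho^{-2}$. Define $\Phi_\rho(x)=\avg_{y\in B(x,\rho/4)}\nabla u^y(x)$. This field depends only on the atoms in $B(x,2\rho)$, and it commutes with isometries. We claim that w.o.p., for $\Lambda^{A'}\le\rho\le L/10$ and every ball $B'$ of radius at least $\rho$,
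\begin{equation}\label{eq:local}
\avg_{B'}|\nabla\phi^s-\Phi_\rho|\lesssim\rho^{-\gamma/4}.
\end{equation}
By \eqref{eq:pert} and \eqref{eq:cubic} we may take $s=0$. Normalize $\phi$ so that $|\phi|\le\Delta=\rho^{1-\gamma}$ on $B$. Then $|u^y|\le2\Delta$ by \eqref{eq:contr}. Truncate $\phi$ between $\pm\dist(\cdot,B^c)$ to get a competitor $\phi^\circ$ for $u^y$. Truncate $u^y$ between the two extreme 1-Lipschitz extensions of $\phi|_{B^c}$ to get a function $v$. Then $\phi-v$ and $\phi^\circ-u^y$ both equal $\phi-u^y$ in $B$, except in a boundary shell of width $3\Delta$, and both vanish off $B$. By \eqref{eq:noise} and \eqref{eq:vi},
\[
\langle\phi-v,f\rangle\lesssim\Lambda\Delta\rho^2+m\Delta^2\rho^3\lesssim\Lambda\rho^{3-\gamma}.
\]
Now \eqref{eq:mono} and \eqref{eq:cubic} give $\avg_{B(y,\rho/2)}|\nabla\phi-\nabla u^y|\lesssim\Lambda\rho^{-\gamma/3}$. Averaging over $y$ proves \eqref{eq:local}.

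\step{2}{The Poisson limit}
The sample can be coupled with a unit Poisson process so that they agree on a ball of radius $\rho$ with probability $1-O(\rho^3/n)$. Apply \eqref{eq:local} with $L\approx\rho^{10}$ at two radii in $[\rho,\rho^2]$, and use stationarity. It follows that for the Poisson process, $\Phi_\rho$ converges in mean, at rate $\rho^{-\gamma/4}$, to a field $\Phi_\infty$. Under the coupling, $\nabla\phi$ also converges locally to $\Phi_\infty$, at a polynomial rate in $L$. So $\Phi_\infty=\nabla\phi_\infty$. This field is an isometry-covariant function of the Poisson process, and hence ergodic.

For a 1-Lipschitz function, let $\varsigma(x)$ be the least dyadic $K\ge1$ such that $\bar B(x,3K)$ contains no ray of length $K$. Cells meeting $B(x,1)$ have radius less than $\varsigma(x)$. There are $O(\varsigma^3)$ of them, so
\begin{equation}\label{eq:sigma10}
\int_{B(x,1)}\big(|[e]|^2+|[T]|^2\big)d\cc\lesssim\varsigma(x)^{10}.
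\end{equation}
Let $\Theta_K[\Phi](x)=\sup_{B(x,3K)}|k_{K/4}*\Phi|$. If $\varsigma(x)>K$, then $\Theta_K[\nabla\phi](x)\ge1/2$. Use the coupling with $L$ a large power of $K$, together with Lemma \ref{lem:flat}. This gives $\PP(\Theta_K[\Phi_\infty]>1/10)\lesssim_qK^{-q}$ for every $q$. Thus $\varsigma$ has all moments for $\phi_\infty$.

The absence of rays of a given length in a closed ball is stable under uniform convergence. So near each point, $\phi_\infty$ is a limit of minima of cones over a fixed finite set of atoms. It is therefore such a minimum itself. Its cells have volume at least one, so $N_{ij}>0$, and by \eqref{eq:polar} the volumes equal one.

\step{3}{Mesoscopic averages}
From now on let $\rho_*=\exp((\log\log L)^2)$. Consider a stationary $[0,1]$-valued field depending on the atoms within distance $20\rho_*$. By \eqref{eq:freedman}, w.o.p.\ its averages over all balls of radius at least $\rho_*^4$ are within $O(1/\rho_*)$ of its Poisson mean. Apply this to $1\{\Theta_K[\Phi_{\rho_*}]>1/4\}$ and use \eqref{eq:local}. The set $\{\varsigma>K\}$ occupies a fraction $O(K^{-q}+\rho_*^{-\gamma/4})$ of each such ball, and it is empty for $K\ge\Lambda^{2A}$. Hence, for all perturbations,
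\begin{equation}\label{eq:moments}
\avg_B\varsigma^{100}\lesssim1\quad\text{on all balls of radius at least }\rho_*^4 .
\end{equation}

We record a compactness fact. Suppose that $\avg_{B_\rho}\varsigma^{100}\lesssim1$ and $\cE(u;B_\rho)\le\rho^3$, and let $\bar u=k_1*u$. By \eqref{eq:sigma10} and H\"older's inequality, $\bar u(\rho\,\cdot)/\rho$ is locally bounded in $W^{1,7/4}$ modulo constants. So it is locally precompact in $L^3$. If also $\sup\varsigma=\rho^{o(1)}$, then \eqref{eq:crude} bounds $|\{u\}-\bar u|$ by $\rho^{o(1)}$ times the root of the energy in a ball of radius $\rho^{o(1)}$.

\step{4}{The constant $\kappa$}
In the Poisson limit, consider translation-covariant functions on the faces that are odd under exchange of the two sides. Give them the inner product $\langle a\,b\rangle=\E\int_{[0,1]^3}ab\,d\cc$. Since $c_{ij}\lesssim\varsigma^3/t_{ij}$, the jump $[v]$ of a bounded covariant function $v$ on the atoms has finite norm. Let $\mathcal P$ be the closure of these jumps. By the mass transport principle, $\mathcal P^\perp$ consists of the \emph{divergence-free} fields, whose integral over the boundary of each cell vanishes.

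The field $[e]\cc$ is minus the normal surface measure, so $[e]\in\mathcal P^\perp$. As $Tx-x$ is stationary and integrable, $\langle[T]\otimes[e]\rangle=-I$. Let $\mathsf H$ be the projection of $[T]$ on $\mathcal P^\perp$. By isotropy,
\[
\langle\mathsf H\otimes[T]\rangle=\langle\mathsf H\otimes\mathsf H\rangle=\kappa I
\]
for some finite $\kappa$. It is positive, because $\langle\mathsf H\otimes[e]\rangle=-I$. We claim that almost surely
\begin{equation}\label{eq:divcurl}
\sup\Big\{\Big|\int k_s\,(\mathcal Ju-\kappa Du)\Big|:u\text{ harmonic in }B_{2s},\ \cE(u;B_{3s})\le s^3\Big\}\to0\quad\text{as }s\to\infty.
\end{equation}
We have $\sup_{B_{10s}}\varsigma=s^{o(1)}$, so we may replace $k_s$ by $\{\zeta\}$, where $\zeta=k_s\circ T$. The integrand is then $\{\zeta\}[u]\big(([T]-\mathsf H)+\Xi\big)$ with $\Xi=\mathsf H+\kappa[e]$.

Approximate $[T]-\mathsf H$ by a jump $[v]$ with $v$ bounded. The ergodic theorem and the Cauchy--Schwarz inequality control the error. By harmonicity, $\int\{\zeta\}[u][v]\,d\cc=-\int\{v\}[u][\zeta]\,d\cc=O(1/s)$.

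Since $\Xi$ is divergence-free, $\int\{\zeta\}[u]\Xi\,d\cc=-\int\{u\}[\zeta]\Xi\,d\cc$. Subtract a constant from $u$ and use the end of Step 3. The right side equals $-\int\bar u\,\nabla k_s\cdot F+o(1)$, where $F=k_1*([T]\otimes\Xi\,\cc)$. The field $F$ is stationary, has a finite moment of order $3/2$, and has mean $\kappa I-\kappa I=0$. By the ergodic theorem $F(s\,\cdot)\to0$ weakly in $L^{3/2}_{\rm loc}$, while $\bar u(s\,\cdot)/s$ is precompact in $L^3$. This proves \eqref{eq:divcurl}.

\step{5}{Transfer to the torus}
Fix $\epsilon>0$. Choose $s$ so that, with probability at least $1-\epsilon$, the supremum in \eqref{eq:divcurl} is at most $\epsilon/2$ and $\varsigma\le s/100$ on $B_{10s}$. On this event, consider any minimum of cones $\phi^*$ with the same atoms in $B_{10s}$. If $\nabla\phi^*$ is close enough to $\nabla\phi_\infty$ in $L^1(B_{10s})$, then every $u$ that is harmonic in $B_{2s}$ for the network of $\phi^*$ satisfies
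\begin{equation}\label{eq:star}
\Big|\int k_s\,(\mathcal Ju-\kappa Du)\Big|\le\epsilon\big(s^{-3}\cE(u;B_{5s})\big)^{1/2}.
\end{equation}
Otherwise take counterexamples with energy $s^3$ along a sequence $\phi^*\to\phi_\infty$. They are bounded modulo constants by \eqref{eq:crude}. The cells and face measures converge, so a subsequential limit contradicts the choice of $s$.

Call the origin \emph{good} if \eqref{eq:star} holds for all $\phi^*$ with $\int_{B_{10s}}|\nabla\phi^*-\Phi_{\rho_*}|\le\rho_*^{-\gamma/8}$, and define good points by translation. This event is local and universally measurable. For large $L$ its Poisson probability is at least $1-2\epsilon$. By Step 3 and \eqref{eq:local}, w.o.p.\ the translate of \eqref{eq:star} holds, for every perturbation, at all but a fraction $3\epsilon$ of the points of each ball of radius at least $\rho_*^4$. At the remaining points use the Cauchy--Schwarz inequality, \eqref{eq:sigma10} and \eqref{eq:moments}.

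Thus, if $u$ is harmonic in a ball $2B$ of radius $2\rho\ge\rho_*^5$, and $Y$ is supported in $B$ with $|Y|+\rho|\nabla Y|\le1$, then
\begin{equation}\label{eq:fluxrel}
\Big|\int Y\cdot(\mathcal Ju-\kappa Du)\Big|\lesssim\epsilon^{1/4}\rho^{3/2}\cE(u;2B)^{1/2}.
\end{equation}
The same argument with constant $Y$, together with \eqref{eq:moments}, gives (b).

\step{6}{Decay of energy}
There is $C_0$ with the following property. For every $K\ge10$, if $\epsilon$ is small and $L$ is large, all $u$ harmonic in a ball $B_\rho$ with $\rho\ge\rho_*^6$ satisfy
\[
\cE(u;B_{\rho/K})\le C_0K^{-3}\cE(u;B_\rho).
\]
To see this, take a sequence with $\epsilon\to0$, $L\to\infty$ and $\cE(u;B_\rho)=\rho^3$. Along a subsequence, $\bar u(\rho\,\cdot)/\rho$ converges in $L^3_{\rm loc}$. Testing $\mathcal Lu=0$ with a smooth function of the atoms and using \eqref{eq:fluxrel} shows that the limit is harmonic in the usual sense. It is therefore Lipschitz on the ball of radius $1/2$, with a universal constant.

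Testing $\mathcal Lu=0$ with $\zeta^2(u-c)$, for a cutoff $\zeta$, gives
\[
\cE(u;B_{\rho/K})\lesssim(K/\rho)^2\int_{B_{2\rho/K}}\{u-c\}^2|[T]|^2d\cc .
\]
By Step 3 and H\"older's inequality, the right side is eventually at most $C_0(\rho/K)^3$ for a suitable constant $c$, as claimed.

Choose $K$ with $\log C_0/\log K\le\varepsilon$. Iterating down to radius $C\ell^3$ loses at most a factor $O(\ell)$, and \eqref{eq:crude} gives (a).
\end{proof}

\section{Proof of Proposition \ref{prop:ref}}

The first bound in (i) is Lemma \ref{lem:flat}. Let $\beta$ be the periodic function with $\sum\beta_i=0$ for which $h_i=X_i+\beta_i$ is harmonic. Then $\cE(h;\T)\le\int|[T]|^2d\cc\lesssim L^3$. Lemmas \ref{lem:reg} and \ref{lem:acyclic} give
\begin{equation}\label{eq:h}
\osc_xh\prec1,\qquad c_{ij}|h_i-h_j|\prec1 .
\end{equation}
For a coordinate $h^m$, let $\mathfrak J^m$ be the vector measure that carries the current $c_{ij}(h^m_j-h^m_i)$ along each segment from $X_i$ to $X_j$. It is divergence-free. By cubic symmetry, $\E\,\mathfrak J^m(\T)$ is $\kappa_Ln$ times the $m$th basis vector, and this defines $\kappa_L$. Lemma \ref{lem:reg}(b) gives $\kappa_L\to\kappa$. Here and below the bad event is negligible, since by \eqref{eq:c} and \eqref{eq:crude} all quantities are polynomially bounded.

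\step{1}{Green function bounds}
Let $\mathcal Lv=1_i-1_j$ for two unit cells near $x$. By \eqref{eq:crude}, $\cE(v;\T)=v_i-v_j\prec1$. We claim that
\begin{equation}\label{eq:dipole}
\osc_yv\prec(1+|x-y|)^{-3}.
\end{equation}
We may assume that $\rho=|x-y|/20\ge\ell^4$. Let $B=B(y,\rho)$, and let $v'$ solve $\int[v'][\,\cdot\,]\,d\cc=\int_B[v][\,\cdot\,]\,d\cc$. Then $\cE(v';\T)\le\cE(v;B)$, and $v'$ is harmonic in $B(x,\rho)$. So
\[
\cE(v;B)=v_i'-v_j'\prec\rho^{-3/2}\cE(v;B)^{1/2}.
\]
A second application of Lemma \ref{lem:reg}(a) gives \eqref{eq:dipole}.

Let $\sd(x)=1+\dist(x,\{z,z'\})$. If $\mathcal Lu=1_z-1_{z'}$, then $u_i-u_j=v(z)-v(z')$. Sum \eqref{eq:dipole} along a path from $z$ to $z'$ that first moves radially away from $x$. This gives
\begin{equation}\label{eq:green}
\osc_xu\prec\sd(x)^{-2},
\end{equation}
provided that $\sd(x)\ge\ell^4$ or all masses equal one. Let primes denote the sample with $z$ moved to $z'$, and put $\psi=\phi'-\phi$. By \eqref{eq:move} and the Lipschitz bound, the oscillation of $\psi$ on $B(x,\ell^3)$ is $\prec\sd(x)^{-2}$.

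\step{2}{Concentration}
We use the moment inequality \cite[Theorem 2]{BBLM}
\[
\|H-\E H\|_q\lesssim_q\Big\|\Big(\sum_i(H-H^{(i)})^2\Big)^{1/2}\Big\|_q,\qquad q\ge2,
\]
where $H^{(i)}$ has $X_i$ resampled. Suppose that $|H'-H|\prec b(z)+b(z')$ w.o.p., with $b$ deterministic and varying by a bounded factor on unit balls. Then $|H-\E H|\prec\|b\|_{L^2}$ w.o.p. Suprema over base points are handled by a fine net.

For $H=\phi(x)-\phi(y)$ with $|x-y|\ge1$, take $b(z)=\int_{[x,y]}(1+|\cdot-z|)^{-2}$. Then $\|b\|_2^2\prec|x-y|$ and $\E H=0$, which completes (i). By \eqref{eq:slab}, $\int_{B(x,1)}|T-T'|\prec\sd(x)^{-2}$. So for $H=k_t*J(x_0)$ we may take $b(z)=(t+|z-x_0|)^{-2}$. Since $\E H=0$ by reflection symmetry, this gives the first bound in (ii).

\step{3}{Correctors}
Let $t=L^{1/2}$ and $\mathsf w(y)=(t+|y-x_0|)^{-2}$. Let $H=\int Y\cdot\mathfrak J^m$ for a deterministic field with $|Y|\lesssim\mathsf w$. Write $Y_{ij}$ for its integral along an edge, and choose a periodic $u$ such that $v=Y+[u]$ is divergence-free for the conductances $c'$. Superposing \eqref{eq:dipole} gives $\osc_yu\prec\mathsf w(y)$. So $|v_{ij}|\prec\mathsf w$ and, by Lemma \ref{lem:acyclic}, $c'_{ij}|v_{ij}|\prec\mathsf w$.

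Extend $\beta$ to $z'$ and $u$ to $z$ by their values at a nearby atom. Since $h$ is $c$-harmonic and $h'-h$ is periodic,
\[
H'-H=\sum_{\{i,j\}}(c'_{ij}-c_{ij})(h^m_j-h^m_i)\,v_{ij}.
\]
By Lemma \ref{lem:stab} and \eqref{eq:h}, this is $\prec\int\mathsf w\,(1\wedge\cK\sd^{-2})$. Lemma \ref{lem:close} gives
\begin{equation}\label{eq:Kavg}
\int_B(1\wedge\cK\xi)\prec|B|\xi+1\qquad\text{for balls $B$ and constants $\xi$}.
\end{equation}
The region where $t+|y-x_0|\approx\rho$ and $\sd\approx\rho'$ is covered by $O(1)$ balls of radius $\rho\wedge\rho'$, so it contributes $\prec(\rho\vee\rho')^{-1}+t^{-2}$. Hence $|H'-H|\prec(t+\sd(x_0))^{-1}$, and Step 2 gives $|H-\E H|\prec L^{1/2}$.

The same bound holds for $H=\int g\,\beta^m(Tx)\,dx$ with $g=k_t(\cdot-x_0)-L^{-3}$. Indeed, let $\mathcal L'u(i)=\int_{V_i'}g$, so that $\osc_yu\prec\mathsf w(y)$ by \eqref{eq:green}. Then
\[
H'-H=\sum_{\{i,j\}}(c_{ij}-c'_{ij})(h^m_j-h^m_i)(u_j-u_i)+\int g\,\big(\beta^m(T'x)-\beta^m(Tx)\big).
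\]
The sum is treated as before. The integral is $\prec\int|g|\,\sd^{-2}$, by \eqref{eq:slab} and Lemma \ref{lem:acyclic} applied to the flow $|V_i\cap V_j'|$. Here $\E H=0$ by stationarity. With \eqref{eq:h}, this proves (iii).

Next, write
\[
k_1*\mathfrak J^m=\mathfrak J^m(\T)/n+\operatorname{curl}S^m,\qquad S^m=\operatorname{curl}\mathsf G*k_1*\mathfrak J^m .
\]
Taking $Y$ constant of size $L^{-2}$ shows that $\mathfrak J^m(\T)/n$ is within $\ell^CL^{-1/2}$ of its mean. The components of $k_t*S^m(x_0)$ have the form $\int Y\cdot\mathfrak J^m$ with $|Y|\lesssim\mathsf w$ and $\int Y=0$. Finally, $|S^m-k_t*S^m|\prec t$, because $|k_1*\mathfrak J^m|\prec1$. Hence
\begin{equation}\label{eq:Sm}
|S^m|\prec L^{1/2}.
\end{equation}

\step{4}{Proof of (iv)}
Let $m_{ij}=|\{T=X_i,\ T'=X_j\}|$ for $i\ne j$. Fix $x$ with $\xi=\xi(x)\le1$, and let $m^\circ_{ij}$ be the same quantity for the exact cells of the weights $w+\alpha(x)\psi$. By the hypothesis, $T'$ differs from this exact assignment near $x$ only on slabs of width $\prec\delta t_{jk}$. So $|m_{ij}-m_{ij}^\circ|\prec\delta$ by \eqref{eq:slab}.

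The flow $m^\circ$ runs from higher to lower $\psi$ and has divergence $\prec\xi$. By \eqref{eq:slab} and Lemma \ref{lem:acyclic}, $m_{ij}\prec\xi$. Combining this with \eqref{eq:h} and Lemma \ref{lem:stab}, we get, for edges near $x$,
\[
\big|m_{ij}-\alpha(x)c_{ij}(\psi_i-\psi_j)_+\big|\,|h_i-h_j|\prec\delta+\xi\wedge\cK\xi^2 .
\]
Both bounds are trivial where $\xi>1$.

Write $\approx$ for equality up to the error allowed in (iv), and let $Y=\alpha Z$. We have $\sum d_iZ(X_i)\cdot\beta_i=\int[(Z\cdot\beta)(Tx)-(Z\cdot\beta)(T'x)]\,dx$. By (iii) and the last two bounds,
\begin{align*}
\int Z\cdot(T-T')+\sum_id_iZ(X_i)\cdot\beta_i&\approx\int Z(x)\cdot\big(h(Tx)-h(T'x)\big)dx\\
&\approx\int\{Y\}\cdot[h][\psi]\,d\cc=-\int\{\psi\}[Y]\cdot[h]\,d\cc,
\end{align*}
where the last step uses harmonicity. In the last integral we may replace $\psi$ by $k_1*\psi_1$, which differs from it by $\prec\xi$ at the atoms. Undoing the summation by parts and using \eqref{eq:h}, we arrive at
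\[
\sum_m\int Y_m\nabla\psi_1\cdot(k_1*\mathfrak J^m).
\]
The constant part of $k_1*\mathfrak J^m$ contributes $\approx\kappa_L\int Y\cdot\nabla\psi_1$. The curl contributes $\pm\sum_m\int S^m\cdot(\nabla Y_m\times\nabla\psi_1)$, which is $\approx0$ by \eqref{eq:Sm}, since $|\nabla\psi_1|\prec\xi$.

\step{5}{The second bound in (ii)}
Let $Z$ be $k_t(\cdot-x_0)$ times a basis vector, and let $H=\int Z\cdot(J-\kappa_L\nabla\phi)$. By reflection symmetry, $\E H=0$. Moving an atom gives
\[
H'-H=\int Z\cdot(T-T')-\kappa_L\int Z\cdot\nabla\psi .
\]
Redefine $T'=T$ on the cell of $z'$, and apply (iv) with $\alpha=1$, $\delta=0$ and $\xi=\ell^C\sd^{-2}$. The defects $d_i$ vanish except near $z$ and $z'$, and $|\psi-\psi_1|\prec\xi$. Using (iii) and \eqref{eq:Kavg}, we find
\[
|H'-H|\prec L^{1/2}t^{-1}(t+\sd(x_0))^{-2}.
\]
Step 2 now gives $|H|\prec L^{1/2}t^{-3/2}$, which completes the proof.\qed

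\begin{thebibliography}{99}
\bibitem{ACB} M. Arjovsky, S. Chintala, L. Bottou. Wasserstein generative adversarial networks. \emph{ICML}, 2017.
\bibitem{AGGT} V. Armegioiu, M. Goldman, F. Grotto, D. Trevisan. Exact asymptotics for the 2D Euclidean random matching problem. arXiv:2609.08717, 2026.
\bibitem{AFK} S. Armstrong, S. Ferguson, T. Kuusi. Homogenization, linearization, and large-scale regularity for nonlinear elliptic equations. \emph{Comm. Pure Appl. Math.} 74, 2021.
\bibitem{AL} M. Avellaneda, F.-H. Lin. Compactness methods in the theory of homogenization. \emph{Comm. Pure Appl. Math.} 40, 1987.
\bibitem{BBR} F. Bassetti, A. Bodini, E. Regazzini. On minimum Kantorovich distance estimators. \emph{Statist. Probab. Lett.} 76, 2006.
\bibitem{BJGR} E. Bernton, P. Jacob, M. Gerber, C. Robert. On parameter estimation with the Wasserstein distance. \emph{Inf. Inference} 8, 2019.
\bibitem{BBLM} S. Boucheron, O. Bousquet, G. Lugosi, P. Massart. Moment inequalities for functions of independent random variables. \emph{Ann. Probab.} 33, 2005.
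\bibitem{CLPS} S. Caracciolo, C. Lucibello, G. Parisi, G. Sicuro. Scaling hypothesis for the Euclidean bipartite matching problem. \emph{Phys. Rev. E} 90, 2014.
\bibitem{dBGM} E. del Barrio, E. Gin\'e, C. Matr\'an. Central limit theorems for the Wasserstein distance between the empirical and the true distributions. \emph{Ann. Probab.} 27, 1999.
\bibitem{survey} E. del Barrio, A. Gonz\'alez-Sanz, J.-M. Loubes, D. Rodr\'iguez-V\'itores. Distributional limit theory for optimal transport. Preprint, 2025.
\bibitem{dBL} E. del Barrio, J.-M. Loubes. Central limit theorems for empirical transportation cost in general dimension. \emph{Ann. Probab.} 47, 2019.
\bibitem{DY} V. Dobri\'c, J. Yukich. Asymptotics for transportation cost in high dimensions. \emph{J. Theoret. Probab.} 8, 1995.
\bibitem{DGO} M. Duerinckx, A. Gloria, F. Otto. The structure of fluctuations in stochastic homogenization. \emph{Comm. Math. Phys.} 377, 2020.
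\bibitem{Feng} S. Feng. Fluctuations of the quadratic matching cost on the flat torus: dimensions five and higher. arXiv:2610.14304, 2026.
\bibitem{FM} S. Feng, G. Mordant. Fluctuations of the quadratic matching cost on the flat torus: dimensions two, three and four. arXiv:2609.26597, 2026.
\bibitem{Fre} D. Freedman. On tail probabilities for martingales. \emph{Ann. Probab.} 3, 1975.
\bibitem{GO} A. Gloria, F. Otto. An optimal variance estimate in stochastic homogenization of discrete elliptic equations. \emph{Ann. Probab.} 39, 2011.
\bibitem{GHO} M. Goldman, M. Huesmann, F. Otto. Quantitative linearization results for the Monge--Amp\`ere equation. \emph{Comm. Pure Appl. Math.} 74, 2021.
\bibitem{GKT} M. Goldman, L. Koch, D. Trevisan. Large-scale regularity theory for optimal $p$-transport maps and application to concentration in the matching problem. arXiv:2611.25660, 2026.
\bibitem{Gri} P. Grisvard. \emph{Elliptic Problems in Nonsmooth Domains}. Pitman, 1985.
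\bibitem{HMS} M. Hallin, G. Mordant, J. Segers. Multivariate goodness-of-fit tests based on Wasserstein distance. \emph{Electron. J. Stat.} 15, 2021.
\bibitem{HS} M. Huesmann, K.-T. Sturm. Optimal transport from Lebesgue to Poisson. \emph{Ann. Probab.} 41, 2013.
\bibitem{KMT} J. Kitagawa, Q. M\'erigot, B. Thibert. Convergence of a Newton algorithm for semi-discrete optimal transport. \emph{J. Eur. Math. Soc.} 21, 2019.
\bibitem{Led} M. Ledoux. A fluctuation result in dual Sobolev norm for the optimal matching problem. Preprint, 2019.
\bibitem{SGK} R. Sadhu, Z. Goldfeld, K. Kato. Limit distribution theory for the smooth 1-Wasserstein distance with applications. arXiv preprint, 2021.
\bibitem{vdV} A. van der Vaart. \emph{Asymptotic Statistics}. Cambridge University Press, 1998.
\end{thebibliography}
\end{document}
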